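# Mixed-integer linear and quadratic programming in single-exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that solves integer programs with $n$ integer variables in time $2^{O(n)}$ times a polynomial in the input size. The previous bound was $(\log 2n)^{O(n)}$. The algorithm allows any number of continuous variables and a convex quadratic objective. It also gives an approximation scheme for indefinite objectives with the same dependence on $n$. The main tool is a dimension-free covering theorem, which also yields the conjectured bounds $O(n)$ for the flatness constant and $O(\log n)$ for subspace flatness.

## 1. Introduction

Consider, with rational data, the problem
$$\min\{x^{T}Hx+h^{T}x:\ Ax\le b,\ x\in\mathbb Z^n\times\mathbb R^{d-n}\}.\tag{MIQP}$$
Write $f$ for the objective. A feasible $x$ is *$\epsilon$-approximate* if $f(x)-f_{\min}\le\epsilon(f_{\max}-f_{\min})$, where the extrema are over the feasible set.

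**Previous results.** Del Pia [DP23] found $\epsilon$-approximate solutions in polynomial time when $n$ and the rank of $H$ are fixed. He later replaced the rank by the number of negative eigenvalues [DP26], and solved the convex case exactly for fixed $n$ [DP25]. When all of $d$ is fixed, the problem is exactly solvable in polynomial time [AH], but it is W[1]-hard in $d$ [He].

These algorithms rest on Lenstra's algorithm for the linear case [Le]. Whether that case can be solved in time $2^{O(n)}$ has been a central open problem of integer programming. Kannan [Ka] obtained $n^{O(n)}$, and Reis and Rothvoss [RR] obtained $(\log 2n)^{O(n)}$; see also [AC]. Time $2^{O(n)}$ was known for approximate feasibility [Da14], and when the residues of a solution modulo an integer of order $n$ are supplied [DER].

On the geometric side, the best bounds are due to Letwin, Reis and Rothvoss [LRR]. They are $O(n\sqrt{\log n})$ for the flatness constant and $O(\log^{3/2}n)$ for subspace flatness.

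**New results.** All algorithms are randomized with bounded error and may use exponential space. The polynomial factors have absolute degree.

**Theorem 1.** *Mixed-integer linear programs, and (MIQP) with $H\succeq0$, can be solved exactly in time $2^{O(n)}\mathrm{poly}(\mathrm{size})$.*

**Theorem 2.** *If (MIQP) is feasible and bounded below and $H$ has $k$ negative eigenvalues, an $\epsilon$-approximate solution can be found in time $2^{O(n)}(2d/\epsilon)^{O(k)}\mathrm{poly}(\mathrm{size})$.*

Let $\mu(K,\Lambda)=\min\{t:tK+\Lambda=\mathbb R^n\}$ be the covering radius.

**Theorem 3.** *Let $K\subset\mathbb R^n$ be a convex body and $\Lambda$ a full-rank lattice.*

*(a) If the interior of $K$ contains no point of $\Lambda$, then $K$ has lattice width $O(n)$.*

*(b) With $W$ ranging over proper lattice subspaces,*
$$\mu(K,\Lambda)\le O(\log 2n)\cdot\max_W\Big(\frac{\det(\Lambda/W)}{\operatorname{vol}(K/W)}\Big)^{1/(n-\dim W)} .$$

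Simplices show that both orders are optimal [KL].

**Method and credit.** Sections 3 and 4 prove that a convex body in isotropic position covers space whenever all quotients of the lattice have small determinant. Section 5 finds the quotients that violate this condition. Sections 6 and 7 give a branching scheme whose tree has size $2^{O(n)}$, up to a polynomial factor.

The covering theorem uses the recent proof of the Kannan–Lovász–Simonovits (KLS) conjecture [BKL, BK]. It borrows basis-type divisors [FO], bases adapted to two filtrations [AZ], and minimal destabilizing centers [Zh] from K-stability. Its fixed-point step is in the spirit of [SW], and its smoothing step uses the Stein kernels of [CFP]. The idea of working with a density that varies slowly in every direction comes from work of Guo, Fang and Lu on the Komlós conjecture.

## 2. Preliminaries

The letters $C,c$ denote positive absolute constants that may change. Expectations of convex sets are Minkowski averages.

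**Lattices.** A subspace is *rational* if it is spanned by lattice vectors. In a Euclidean space we identify the quotient by $W$ with the projection onto $W^\perp$. The *density* of a lattice $L$ of rank $k\ge1$ is $\det(L)^{-1/k}$. We call $L$

- *$t$-fine* if every nonzero quotient $L/W$ by a rational subspace has density at least $t$;
- *$t$-sparse* if every nonzero sublattice has density at most $t$.

The function $W\mapsto\log\det(L\cap W)$ is submodular. Hence $L$ is $t$-fine if $L\cap U$ and $L/U$ are. Every lattice has a canonical filtration $0=U_0\subset\dots\subset U_l$. Its layers $(L\cap U_i)/U_{i-1}$ are both $\delta_i$-fine and $\delta_i$-sparse, with $\delta_1>\dots>\delta_l$. In particular $L\cap U_i$ is $\delta_i$-fine.

If $0\in\operatorname{int}K$ and $W$ is rational, then [KL]
$$\mu(K,\Lambda)\le\mu(K\cap W,\Lambda\cap W)+\mu(K/W,\Lambda/W).\tag{1}$$

**Log-concave measures.** A measure is *isotropic* if it is centered with covariance $I$. It is *round* if its covariance lies between $I/4$ and $4I$. For a body these terms refer to the uniform measure. We use the following facts.

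- **(L1)** There is an absolute $\kappa\ge2$ such that $\operatorname{Var}\phi(X)\le\kappa\,\mathbb E|\nabla\phi(X)|^2$ for every isotropic log-concave $X$ and smooth $\phi$ [BKL, Theorem 1.1].
- **(L2)** A round log-concave density $q$ on $\mathbb R^k$ satisfies $C^{-k}\le\sup q\le C^k$. The upper bound is the slicing theorem [KlL].
- **(L3)** A halfspace containing the mean of a log-concave measure has probability at least $1/e$ (Grünbaum).
- **(L4)** A log-concave density $q$ on $\mathbb R^k$ with Fisher information $I(q)=\int|\nabla q|^2/q$ satisfies $(\sup q)^{1/k}\le\sqrt{I(q)/k}$. This combines the entropy bound $\log\sup q\le k-h(q)$ with Stam's inequality $h(q)\ge\frac k2\log(2\pi ek/I(q))$.

## 3. A lemma on Laurent polynomials

Let $\Lambda$ be a lattice spanning a space $V$ of dimension $m\ge1$. Fix nonempty finite sets $S_1,\dots,S_k\subset\Lambda$. A probability vector $a$ defines a random set $S$, equal to $S_i$ with probability $a_i$. Let $X$ be uniform in $S$.

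For rational $W$, let $\pi:\Lambda\to\Lambda/W$ be the projection. A *lift* is any map $\sigma:\Lambda/W\to\Lambda$ with $\pi\sigma=\mathrm{id}$. It need not be additive. Put
$$s_\sigma=\#\{x\in S:\ x-\sigma(\pi x)=X-\sigma(\pi X)\}.$$
This is the size of a slice of $S$ through $X$ transversal to $W$.

**Lemma 4.** *There are a continuous function $\tau(a)\ge0$ and, whenever $\tau(a)>0$, a nonzero rational subspace $W(a)$, with the following properties.*

1. *If $a^{(l)}\to a$, $\tau(a)>0$, and $W(a^{(l)})=U$ for all $l$, then $U\subseteq W(a)$.*
2. *For $W=W(a)$, the polytope $\tau(a)^{-1}\mathbb E\operatorname{conv}(S\cap(X+W))$, translated into $W$, covers $W$ modulo $\Lambda\cap W$.*
3. *Let $W=0$, or let $W=W(a)\ne V$. Put $r=m-\dim W$. Then $\tau(a)\ge\frac16\mathbb E\,s_\sigma^{1/r}-1$ for every lift $\sigma$.*

We recall some terminology. On a smooth complex variety, a *valuation* $v$ is the order of vanishing along a prime divisor on a proper birational model. Its *center* is the image of that divisor, and $A(v)\ge1$ is its log discrepancy.

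An effective real divisor $D$ is *lc* if $v(D)\le A(v)$ for all $v$. The centers of valuations attaining equality are its *lc centers*. For an ideal $\mathfrak a$, the formal sum $D+\eta\mathfrak a$ is *klt* at a point if $v(D)+\eta v(\mathfrak a)<A(v)$ whenever the center of $v$ contains that point. We use four standard facts.

- **(A1)** These conditions can be checked on a log resolution. The lc centers are the images of the strata formed by the divisors attaining equality there. The sum $\sum c_j\operatorname{div}g_j+\eta\mathfrak a$ is klt at a point exactly when $\prod|g_j|^{-2c_j}|\mathfrak a|^{-2\eta}$ is integrable near it [La, Chapter 9].
- **(A2)** Every component of the intersection of two lc centers of an lc divisor is an lc center (Kawamata, Ambro; see [Fu, Theorem 9.1]).
- **(A3)** In an algebraic one-parameter family, if one member is klt at a point, then so is the general member [La, §9.5].
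- **(A4)** On a Stein manifold of dimension $k$, let $\varphi$ be plurisubharmonic and $\psi$ smooth and strictly plurisubharmonic. Every compactly supported $\bar\partial$-closed $(k,1)$-form in $L^2(e^{-2\varphi-2\psi})$ is $\bar\partial$ of a $(k,0)$-form in $L^2(e^{-2\varphi-2\psi})$ (Hörmander; see [De, Chapter 5]).

**Proof of Lemma 4.** Let $T=\operatorname{Hom}(\Lambda,\mathbb C^*)$, with characters $\chi^x$. Let $\mathcal F_i=\operatorname{span}\{\chi^x:x\in S_i\}$. For a system $\mathcal B=(\mathcal B_i)$ of bases of these spaces, define
$$D_{\mathcal B}=\sum_i\frac{a_i}{|S_i|}\sum_{g\in\mathcal B_i}\operatorname{div}g,\qquad \tau(a)=\sup_{\mathcal B,v}\frac{v(D_{\mathcal B})}{A(v)}.$$
A valuation filters each $\mathcal F_i$, and bases adapted to this filtration maximize $v(D_{\mathcal B})$. Any two filtrations of a finite-dimensional vector space have a common adapted basis.

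The variety of all $\mathcal B$ has a finite stratification with a simultaneous log resolution over each stratum. On these resolutions only finitely many linear forms $a\mapsto v(D_{\mathcal B})/A(v)$ occur. By (A1), $\tau$ is their maximum. So $\tau$ is continuous and the supremum is attained.

*Step 1: the subspace.* Suppose $\tau=\tau(a)>0$. Every $D_{\mathcal B}/\tau$ is lc. Call a subvariety *critical* if it is an lc center of one of these divisors.

Two critical subvarieties are lc centers of the same divisor, because we can adapt $\mathcal B$ to both valuations. By (A2), the components of their intersection are critical. Translates of critical subvarieties are critical, because each $\mathcal F_i$ is translation invariant.

Let $Z$ be a critical subvariety through $1$ of least dimension. It lies in every critical subvariety through $1$. In particular $z^{-1}Z=Z$ for all $z\in Z$, so $Z$ is a proper subtorus. Define $W=W(a)$ by letting $\Lambda\cap W$ be the characters trivial on $Z$. Then $T\cong T_W\times Z$, where $T_W=\operatorname{Hom}(\Lambda\cap W,\mathbb C^*)$.

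For $a'$ near $a$, each of our finitely many linear forms that is maximal at $a'$ is also maximal at $a$. By (A1), a subvariety critical for $a'$ is therefore critical for $a$. This proves (1).

*Step 2: reduction to the fibers.* Choose $v$ with center $Z$ that attains $\tau$. Choose a one-parameter subgroup $\lambda$ of $Z$ whose weights separate the cosets of $W$ meeting $\bigcup S_i$. Adapt $\mathcal B$ both to $v$ and to the filtration by lowest $\lambda$-weight.

For a basis element $g$ of lowest weight $j$, put $g_t(z)=t^{-j}g(\lambda(t)z)$. The limits $g_0$ form a basis system $\mathcal B^0$. Each of them is supported on one fiber $S_i\cap(x+W)$, and each fiber carries as many basis elements as it has points.

For $t\ne0$, the corresponding divisor $D_t$ is a translate of $D_{\mathcal B}$ by an element of $Z$. Thus, for $0<\varepsilon<1$,
$$(1-\varepsilon)D_t/\tau+\varepsilon A(v)\,I_Z$$
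is not klt at $1$, where $I_Z$ is the ideal of $Z$. By (A3), this also holds for $t=0$.

Now $D_0$ and $I_Z$ are pulled back from a divisor $\bar D$ and the maximal ideal $\mathfrak m$ of $1$ on $T_W$. Fix a log resolution of both. Some valuation $u$ on it satisfies
$$(1-\varepsilon)u(\bar D)/\tau+\varepsilon A(v)u(\mathfrak m)\ge A(u)$$
along a sequence $\varepsilon\to0$. Since $u(\bar D)\le\tau A(u)$, we conclude that
$$u\text{ has center }\{1\},\qquad u(\bar D)=\tau A(u).\tag{2}$$

*Step 3: proof of (2) of the lemma.* Let $P\subset W$ be the polytope in that statement. Multiply the elements of $\mathcal B^0$ by characters so that they become functions on $T_W$. Use coordinates $z_j$ on $T_W$. For $y\in W$, put
$$\varphi=\frac{1-\varepsilon}{\tau}\sum_i\frac{a_i}{|S_i|}\sum_{g\in\mathcal B^0_i}\log|g|+\varepsilon A(u)\log|z-1|,$$
$$\psi=\langle y,\log|z|\rangle+\varepsilon\sum_j\log(|z_j|+|z_j|^{-1}).$$
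Since $\bar D/\tau$ is lc, $e^{-2\varphi}$ is locally integrable away from $1$. By equation (2) it is not integrable near $1$. After a fixed translation of $P$, we also have $\varphi+\psi\le h_Q(\log|z|)+O(1)$. Here $h_Q$ is the support function of $Q=y+(1-\varepsilon)P+O(\varepsilon)[-1,1]^{\dim W}$.

Let $\Omega=\bigwedge dz_j/z_j$, and let $\xi$ be a cutoff function equal to $1$ near the point $1$. By (A4), solve $\bar\partial(\zeta\Omega)=\bar\partial\xi\wedge\Omega$ in the weighted space. Near $1$ the function $\zeta$ is holomorphic, so nonintegrability forces $\zeta(1)=0$.

Thus $F=\xi-\zeta$ is a nonzero holomorphic function, and $\int|F|^2e^{-2h_Q(\log|z|)}<\infty$ with respect to Haar measure. By Parseval's identity, every exponent $x$ in its Laurent series satisfies $\int e^{2\langle x,\theta\rangle-2h_Q(\theta)}d\theta<\infty$. Hence $x\in Q$. Letting $\varepsilon\to0$ gives a lattice point in $y+P$, for every $y$.

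*Step 4: proof of (3).* Consider an $s$-dimensional space of functions near a point of $\mathbb C^r$. In an adapted basis, the $j$th smallest vanishing order $\beta_j$ satisfies
$$j\le\binom{\beta_j+r}{r}\le\big(e(1+\beta_j/r)\big)^r.$$
So the average order is at least
$$r\,(s^{1/r}/6-1).\tag{3}$$
The vanishing order at $1\in T$ has log discrepancy $m$. This settles the case $W=0$.

Now let $W=W(a)\ne V$. Split $\Lambda=(\Lambda\cap W)\oplus\Lambda/W$, and write $\sigma(y)=(c(y),y)$. Define a linear map by $\Theta\chi^{(x,y)}=\chi^{(x+c(y),y)}$. For $g=\sum_yg_y\chi^y\in\Theta^{-1}\mathcal F_i$, where the $g_y$ are functions on $T_W$, set
$$\alpha(g)=\min_yu(g_y),\qquad\beta(g)=\text{order of vanishing of }g\text{ along }T_W\times\{1\}.$$
Choose bases adapted to both $\alpha$ and $\beta$, and average with weights $a_i/|S_i|$.

Since $\Theta$ preserves $\alpha$, equation (2) shows that the average of $\alpha$ is at least $\tau A(u)$. The space $\Theta^{-1}\mathcal F_i$ is a direct sum, over the slices of $S_i$, of a character of $T_W$ times a space of functions on $Z$. By equation (3), the average of $\beta$ is at least $r(\mathbb Es_\sigma^{1/r}/6-1)$.

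Let $u_N$ be the monomial valuation with weight $N$ on the divisor defining $u$ and weight $1$ on each local coordinate of $Z$ at $1$. Then $A(u_N)=NA(u)+r$ and $u_N(g)\ge N\alpha(g)+\beta(g)$. Since $u$ has center $\{1\}$, the difference
$$\Theta g-g=\sum_y(\chi^{c(y)}-1)g_y\chi^y$$
has $u_N$-value at least $N(\alpha(g)+1)$. For large $N$, therefore, $u_N(\Theta g)\ge N\alpha(g)+\beta(g)$ for all basis elements. The $\Theta g$ form bases of the $\mathcal F_i$, so
$$\tau\,(NA(u)+r)\ge N\tau A(u)+r(\mathbb Es_\sigma^{1/r}/6-1).$$
Cancelling $N\tau A(u)$ finishes the proof. ∎

## 4. The covering theorem

**Proposition 5.** *Let $\Lambda$ be a full-rank lattice in a Euclidean space $V$. Let $B$ be a random convex body inside a fixed ball, and let $X$ be uniform in $B$. Suppose that for every rational $W$ of codimension $r\ge1$,*
$$\mathbb E\Big(\frac{\operatorname{vol}_r(B\cap(X+W^\perp))}{\det(\Lambda/W)}\Big)^{1/r}>6 .$$
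*Then $\mathbb EB+\Lambda=V$.*

**Proof.** We cut $B$ into pieces so that the subspace of Lemma 4 becomes all of $V$.

Let $R$ bound the diameter of $B$, and let $\ell$ be the length of a shortest nonzero lattice vector. Let $\mathcal W$ be the set of nonzero rational $U$ for which $\Lambda\cap U$ has Euclidean covering radius at most $R$. Such $U$ are spanned by lattice vectors of length at most $2R$, so $\mathcal W$ is finite.

Partition each $U\in\mathcal W$ into cubes of diameter $\ell/4$. Pull this partition back to $V$ by orthogonal projection. For $I\subseteq\mathcal W$, let $B_I$ be the piece of $B$ containing $X$ in the common refinement of the partitions indexed by $I$. Then $X$ is uniform in $B_I$.

For a large integer $N$, put $S=\Lambda\cap NB_I$. If this is empty, replace it by a lattice point nearest to $NX$. For fixed $N$, only finitely many sets $S$ occur.

*Slices.* Let $W\in\mathcal W\cup\{0\}$ be proper, and suppose that all members of $I$ lie in $W$. Then the cuts do not affect slices parallel to $W^\perp$. Choose a lift $\sigma$ whose values stay within bounded distance of $W^\perp$.

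The uniform measure on $S/N$ converges to that on $B_I$. At points converging to an interior point $x$ of $B_I$, the discrete slice has size at least
$$(1-o(1))\,N^r\operatorname{vol}_r(B\cap(x+W^\perp))/\det(\Lambda/W).$$
By Fatou's lemma, for all large $N$ and all of the finitely many such pairs $(W,I)$,
$$\mathbb Es_\sigma^{1/r}>6(N+1).\tag{4}$$

*A fixed point.* For $p\in[0,1]^{\mathcal W}$, include each $U$ in $I$ independently with probability $p_U$. The law of $S$ depends continuously on $p$. Write $\tau(p)$ and $W(p)$ for the objects of Lemma 4.

Suppose $\tau(p)\ge N$. The covering polytope in Lemma 4(2) has diameter at most $R$, so $U=W(p)$ belongs to $\mathcal W$. The diameter is also at most $\ell/4+(1-p_U)R$. Any set covering $U$ modulo $\Lambda\cap U$ has diameter at least $\ell/2$. Hence $p_U<1$.

Let $\mathcal C_U$ be the closure of $\{p:\tau(p)\ge N,\ W(p)=U\}$. Consider the continuous self-map of the cube
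$$p_U\ \longmapsto\ p_U+(\tau(p)-N)_+-\operatorname{dist}(p,\mathcal C_U),\quad\text{truncated to }[0,1],$$
where the distance to the empty set is $1$. By Brouwer's theorem it has a fixed point $p$.

If $\tau(p)>N$, the coordinate $U=W(p)$ would increase. So $\tau(p)\le N$. It follows that $p\in\mathcal C_U$ whenever $p_U>0$.

We have $p\ne0$, since otherwise (4) and Lemma 4(3) with $W=0$ would give $\tau(p)>N$. Thus $p$ lies in some $\mathcal C_U$, and $\tau(p)=N$. By Lemma 4(1), every $U$ with $p_U>0$ lies in $W(p)$. If $W(p)\ne V$, then (4) and Lemma 4(3) again give $\tau(p)>N$.

Therefore $W(p)=V$, and $N^{-1}\mathbb E\operatorname{conv}S$ covers $V$. This set lies within $O(1/N)$ of $\mathbb EB$. Let $N\to\infty$. ∎

**Lemma 6.** *Every isotropic convex body $K$ supports a centered log-concave density $q\in W^{1,1}$ with $\int(\partial_uq)^2/q\le32\kappa|u|^2$ for all $u$.*

**Proof.** Let $X$ be uniform in $K$. By (L1) and the Riesz representation theorem, there are vector fields $w_u$, linear in $u$, such that for all smooth $\phi$,
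$$\mathbb E\langle w_u(X),\nabla\phi(X)\rangle=\mathbb E\langle X,u\rangle\phi(X),\qquad\mathbb E|w_u(X)|^2\le\kappa|u|^2.$$
Linear $\phi$ give $\mathbb Ew_u(X)=u$. Hence $\mathbb E|u-w_u(X)/\kappa|^2\le(1-1/\kappa)|u|^2$.

Take independent copies $X_0,X_1,\dots$ of $X$. Put $c_j=\frac1{4\kappa}(1-\frac1{4\kappa})^j$ and $Y=\sum c_jX_j$. Since $\sum c_j=1$, the vector $Y$ lies in $K$. It is centered and log-concave. Let $q$ be its density.

Define $u_0=u$ and $u_{j+1}=u_j-w_{u_j}(X_j)/\kappa$. Conditioning on all variables except $X_j$ gives
$$\mathbb E\langle u_j-u_{j+1},\nabla\phi(Y)\rangle=(\kappa c_j)^{-1}\mathbb E\langle X_j,u_j\rangle\phi(Y).$$
Summing over $j$ yields $\mathbb E\partial_u\phi(Y)=\mathbb E\xi\phi(Y)$, where $\xi=\sum_j\langle X_j,u_j\rangle/(\kappa c_j)$. The summands are orthogonal, so
$$\mathbb E\xi^2\le16|u|^2\sum_{j\ge0}\Big(\frac{1-1/\kappa}{(1-1/(4\kappa))^2}\Big)^j\le32\kappa|u|^2.$$
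Finally $-\partial_uq/q=\mathbb E[\xi\mid Y]$, and the claim follows. ∎

**Theorem 7 (covering theorem).** *There is an absolute constant $C_1$ with the following property. Let $K$ be a centered round convex body, $V$ a subspace, and $\Lambda$ a $t$-fine lattice spanning $V$. Then $\mu(K\cap V,\Lambda)\le C_1/t$.*

**Proof.** At the cost of a factor $2$, assume $K$ is isotropic. Let $(Y,\eta)$ be uniform under the graph of the density $q$ from Lemma 6. Write $Y=X+Y'$ with $X\in V$ and $Y'\perp V$. Put
$$B=\{x\in V:q(x+Y')\ge\eta\}.$$
Given $(Y',\eta)$, the point $X$ is uniform in the convex body $B$. Since $B+Y'\subseteq K$ and $\mathbb EY'=0$, we have $\mathbb EB\subseteq K\cap V$.

Let $E\subseteq V$ have dimension $r\ge1$, and let $s=\operatorname{vol}_r(B\cap(X+E))$. Condition on $Y$ modulo $E$, and let $q_E$ be the conditional density. The layer-cake formula bounds the conditional probability of $s\le s_0$ by $s_0\sup q_E$. So $s\ge1/(2\sup q_E)$ with conditional probability at least $1/2$.

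Lemma 6 gives $\mathbb EI(q_E)\le32\kappa r$. By (L4) and Jensen's inequality,
$$\mathbb Es^{1/r}\ge\tfrac14\mathbb E(\sup q_E)^{-1/r}\ge\tfrac14(32\kappa)^{-1/2}.$$
Every quotient of $\Lambda$ of rank $r$ has determinant at most $t^{-r}$. So Proposition 5 applies to $(C_1/t)B$. ∎

**Proof of Theorem 3.** Choose the inner product and translate $K$ so that it is isotropic. Widths and covering radii are unaffected.

(a) We have $\mu(K,\Lambda)\ge1$. By Theorem 7, some quotient $\Lambda/W$ of rank $r\ge1$ has determinant at least $(2C_1)^{-r}$.

By (L2), some section of $K$ parallel to $W$ has volume at least $C^{-r}\operatorname{vol}K$. The Rogers–Shephard section–projection inequality then gives
$$\operatorname{vol}(K/W)\le\binom nrC^r\le(Cn/r)^r.$$
The difference body $K'$ of $K/W$ has at most $4^r$ times this volume. By the Bourgain–Milman inequality, its polar has volume at least $(c/n)^r$. Minkowski's theorem now gives a nonzero vector of $(\Lambda/W)^*\subseteq\Lambda^*$ in $Cn(K')^\circ$. The width of $K$ along this vector is at most $Cn$.

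(b) Scale the lattice so that the maximum is at most $1$. This condition passes to quotients. By (L2), $\det\Lambda\le\operatorname{vol}K\le C^n$.

List the densities of the canonical filtration with multiplicity as $\delta_1\ge\dots\ge\delta_n$. Their product is at least $C^{-n}$. Since $\prod_i(n/i)\le e^n$, some $i$ has $\delta_i\ge cn/i$. Thus there is a rational $W$ of dimension $k\ge i$ with $\Lambda\cap W$ being $(cn/k)$-fine. By Theorem 7 and (1),
$$\mu(K,\Lambda)\le Ck/n+\mu(K/W,\Lambda/W).$$
Induction on the dimension gives $\mu(K,\Lambda)\le C\sum_{j\le n}1/j$. ∎

## 5. Splitting a lattice

Dadush [Da19] approximates the canonical filtration within a factor $O(\log n)$ in single-exponential time. We need a constant factor.

**Proposition 8.** *There are an absolute constant $C_2$ and an algorithm $\mathrm{Split}(L,t)$ with the following property. Given a lattice of rank $n$ with rational Gram matrix and a rational $t>0$, it finds a rational $U$ such that $L\cap U$ is $t$-fine and $L/U$ is $C_2t$-sparse. It has error probability $\delta$ and runs in time $2^{O(n)}\mathrm{poly}(\mathrm{size},1/\delta)$.*

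Put $\rho(A)=\sum_{x\in A}e^{-|x|^2/2}$ and $f_L(x)=\rho(L+x)/\rho(L)$. For $L$ of rank $k$ we use the standard bounds (see [Ba])
$$e^{-|x|^2/2}\le f_L(x)\le1,\qquad\rho(L/s)\le s^k\rho(L)\ \ (s\ge1),$$
$$1/\det L\le\rho(L)\le\rho(L\cap W)\rho(L/W).$$

Let $G_L(\Sigma)$ be the covariance of the distribution on $L$ proportional to $e^{-x^T\Sigma^{-1}x/2}$. Poisson summation gives
$$-\nabla^2f_L(0)=I-G_L(I)=G_{2\pi L^*}(I).$$
Regev and Stephens-Davidowitz [RS, Corollary 2.2, Propositions 4.2 and 4.3] prove that $f_L(2x)\ge f_L(x)^4$, and that $f_L$ increases with the Gaussian parameter and with the lattice. Expanding at $0$, for the lattice and its dual, shows that **$G_L(\Sigma)$ is nondecreasing in both $L$ and $\Sigma$**.

**Lemma 9.** *Let $L$ have rank $k$.*

*(a) If $L$ is $1$-sparse, then $\rho(L)\le C^k$. In particular, any ball of radius $O(\sqrt k)$ contains $2^{O(k)}$ points of $L$.*

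*(b) If $G_L(\Sigma)\succeq\Sigma/32$, then in the norm defined by $\Sigma^{-1}$ the lattice has covering radius at most $C\sqrt k$ and is $c$-fine.*

*(c) There is an absolute $t_0$ such that, if $L$ is not $t_0$-sparse, there are a nonzero sublattice $M$ and a positive definite $\Sigma_*\preceq I$ on its span with $G_M(\Sigma_*)\succeq\Sigma_*/2$.*

**Proof.** (a) By the canonical filtration and scaling, it suffices to treat a $1$-fine lattice of determinant $1$. Theorem 7 for the ball bounds its Euclidean covering radius by $C\sqrt k$. Integrating $\rho(L+x)\ge e^{-|x|^2/2}\rho(L)$ over the Voronoi cell gives $\rho(L)\le(2\pi)^{k/2}e^{Ck}$. The bound on points in a ball follows from $f_L\le1$.

(b) Assume $\Sigma=I$, and put $\beta=1/32$. Then
$$f_L(x)\ge\lim_jf_L(x/2^j)^{4^j}\ge e^{-(1-\beta)|x|^2/2}.$$
If $x$ is shortest in its coset, the standard bounds also give
$$f_L(x)\le e^{-(1-\beta/2)|x|^2/2}(2/\beta)^{k/2}.$$
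Thus $|x|^2\le Ck$, and hence $\det L\le C^k$. The hypothesis says $G_{2\pi L^*}(I)\preceq(1-\beta)I$. It passes to sublattices of $L^*$, and therefore to all quotients of $L$.

(c) Consider pairs $(M,Q)$, where $M$ is a primitive sublattice, $Q\ge|\cdot|^2$ is a quadratic form on its span, and $M$ is $1$-fine in the metric $Q$. Only finitely many $M$ occur, each with a compact set of forms. For a large constant $b$, maximize
$$\Psi=\log\rho_Q(M)+\tfrac12\log\det\nolimits_Q(M)-b\operatorname{rank}M,$$
where the subscripts indicate the metric.

The zero lattice has $\Psi=0$. A sublattice of maximum density, with the original metric, has $\Psi>0$ if $t_0\ge e^{2b}$. So the maximizer is nonzero.

Suppose a nonzero quotient of the maximizer had determinant exactly $1$. That quotient would be $1$-sparse, and its kernel would be $1$-fine. By (a), passing to the kernel would increase $\Psi$. Hence all nonzero quotients have determinant less than $1$.

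Only finitely many of these determinants exceed $1/2$. So $Q+\varepsilon\langle u,\cdot\rangle^2$ is admissible for every $u$ and small $\varepsilon>0$. With $\Sigma_*=Q^{-1}$, differentiation gives
$$-\tfrac12u^TG_M(\Sigma_*)u+\tfrac14u^T\Sigma_*u\le0.\qquad∎$$

**Proof of Proposition 8.** We describe a procedure that either finds a nonzero primitive $c$-fine sublattice or concludes that $L$ is $t_0$-sparse. Repeating it in successive quotients, and rescaling, proves the proposition.

The procedure maintains a primitive sublattice $L'$, initially $L$. If a pair $(M,\Sigma_*)$ as in Lemma 9(c) exists, fix one for the analysis. We preserve the invariant $M\subseteq L'$.

On the span of $L'$, define
$$\mathcal T(\Sigma)=2\Big(I+\big(2G_{L'}(\Sigma)+\Sigma/8\big)^{-1}\Big)^{-1}.$$
This is a harmonic mean of two matrices. It is therefore monotone in $\Sigma$, and
$$\mathcal T(\Sigma)\preceq2I,\qquad\mathcal T(\Sigma)\preceq4G_{L'}(\Sigma)+\Sigma/4.$$
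Extend $\Sigma_*$ by zero. If $\Sigma\succeq\Sigma_*$, then $2G_{L'}(\Sigma)\succeq2G_M(\Sigma_*)\succeq\Sigma_*$, and so $\mathcal T(\Sigma)\succeq\Sigma_*$.

Let $k_0$ be a sufficiently large polynomial in the input size, and put $c_k=2-k/k_0$. Starting from $\Sigma_0=4I$, compute for $k<k_0$ matrices satisfying
$$c_{k+1}\mathcal T(\Sigma_k)\preceq\Sigma_{k+1}\preceq c_k\mathcal T(\Sigma_k).$$
This requires estimating $G_{L'}(\Sigma_k)$ only within $\pm c\Sigma_k/k_0$. The discrete Gaussian is subgaussian, so polynomially many samples suffice. They can be drawn in time $2^{O(n)}\mathrm{poly}$ at any width [ADRS]. Since $\Sigma_k\succeq8^{-k}I$, polynomial precision suffices. By induction, $\Sigma_*\preceq\Sigma_{k+1}\preceq\Sigma_k\preceq4I$.

Suppose $\det\Sigma_{k+1}\ge\frac34\det\Sigma_k$ at some step. Then
$$\tfrac34\Sigma_k\preceq\Sigma_{k+1}\preceq8G_{L'}(\Sigma_k)+\tfrac12\Sigma_k.$$
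By Lemma 9(b), $L'$ is $c$-fine, and we return it.

Otherwise the determinant decays geometrically. The LLL algorithm then finds a nonzero $y\in(L')^*$ with $y^T\Sigma_{k_0}y<c/n$. By Lemma 9(b), the span of $M$ is spanned by vectors of $M$ with $\Sigma_*^{-1}$-norm at most $C\sqrt n$. Their integer inner products with $y$ have absolute value less than $1$, so $y\perp M$. Replace $L'$ by $L'\cap y^\perp$ and restart.

There are at most $n$ restarts, and each adds a fixed polynomial to $\log\det L'$. If $L'$ reaches $0$, no $M$ exists, and $L$ is $t_0$-sparse. ∎

## 6. A potential for branching

For a nonempty compact convex set $P$ and a lattice $\Gamma$, define
$$\mathcal V(P,\Gamma)=\sup_{M,x}\frac{\operatorname{vol}_{\dim M}(P\cap(x+M))}{\det(\Gamma\cap M)},$$
where $M$ ranges over rational subspaces. This does not depend on the inner product. The choice $M=0$ gives $\mathcal V\ge1$. We need two properties.

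- **(V1)** If an injective affine map sends $P'$ into $P$, and its linear part sends $\Gamma'$ into $\Gamma$, then $\mathcal V(P',\Gamma')\le\mathcal V(P,\Gamma)$.
- **(V2)** For rational $N$, $\ \mathcal V(P,\Gamma)\le\mathcal V(P/N,\Gamma/N)\cdot\sup_x\mathcal V(P\cap(x+N),\Gamma\cap N)$.

The first is immediate. For the second, apply Fubini's theorem along $M\cap N$ and use (V1) on the base.

A *random $\lambda$-grid* in $\mathbb R^r$, for an integer $\lambda\ge1$, consists of the cubes $a+[-1,\lambda+1]^r$ with $a\in a_0+\lambda\mathbb Z^r$. Here $a_0$ is uniform in $\{0,\dots,\lambda-1\}^r$. Every point lies at depth at least $1$ in some cube.

**Lemma 10.** *The following holds for every sufficiently large absolute constant $t_1$. Let $P$ be a round convex body and $\Gamma$ a full-rank lattice. Let $U$ be a rational subspace of codimension $s$ with $\Gamma\cap U$ being $t_1$-fine. Let $z$ be an orthogonal projection onto a subspace identified with $\mathbb R^r$, where $r\ge1$. For a cube $Q$, put*
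$$\mathcal V_Q=\sup_x\mathcal V\big(P\cap z^{-1}(Q)\cap(x+U),\ \Gamma\cap U\big),$$
*where empty sets contribute $0$. For $0<w\le1/2$, a random $\lambda$-grid satisfies*
$$\mathbb E\sum_Q\mathcal V_Q^{\,w}\le C^{w(r+s)}\Big(1+\frac C{w\lambda}\Big)^r\mathcal V(P,\Gamma)^w.$$

**Proof.** Translate $P$ and the grid so that $P$ is centered. Write $|\cdot|$ for volume in the relevant dimension.

*Step 1: sections far from the center are small.* Let $\mathcal H=\{x:\langle\theta,x\rangle\ge b\}$ contain a fraction $p$ of the volume of $P$. Let $M\subseteq U$ be rational, of codimension $k$ in the whole space. Let $A$ be a nonempty convex subset of $P\cap2\mathcal H$ lying in a translate of $M$. Write $m_M$ for the largest volume of a section of $P$ parallel to $M$.

By (L3), the set $B=P\cap\{\langle\theta,x\rangle\ge0\}$ has volume at least $|P|/e$. Also $(A+B)/2\subseteq P\cap\mathcal H$. Apply Brunn–Minkowski to the sections $B_y$ parallel to $M$:
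$$p|P|\ge2^{-k}\int\sqrt{|A||B_y|}\,dy\ge2^{-k}\sqrt{|A|/m_M}\,|P|/e.$$
Hence $|A|\le e^24^kp^2m_M$.

By (L2), $m_M\le C^k|P|$ and $m_U\ge C^{-s}|P|$. Fineness gives $\det(\Gamma\cap M)\ge t_1^{k-s}\det(\Gamma\cap U)$. For large $t_1$, therefore,
$$|A|/\det(\Gamma\cap M)\le e^2C^sp^2\,\mathcal V(P,\Gamma).\tag{5}$$

*Step 2: depth.* Let $Z$ be the image under $z$ of a uniform point of $P$. Define
$$g(x)=\inf_\theta\Pr[\langle\theta,Z\rangle\ge\langle\theta,x\rangle].$$
This function is log-concave, $g\le1$, and $g(0)\ge1/e$.

If $\beta>\sup_{Q/2}g$, then open halfspaces of probability less than $\beta$ cover $Q/2$. By Helly's theorem, $r+1$ of them suffice. Separating $Q/2$ from the intersection of their complements gives one halfspace containing $Q/2$ with probability at most $(r+1)\beta$. (If that intersection is empty, the bound is trivial.) So (5) implies
$$\mathcal V_Q^{\,w}\le C^{w(r+s)}\,\mathcal V(P,\Gamma)^w\sup_{Q/2}g^w.\tag{6}$$

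*Step 3: summation.* Let $I$ be a set of $k\ge1$ coordinates. Let $q$ be the corresponding marginal density of $Z$, and $g_I$ its depth function. Separating $x$ from the convex set $\{q>q(x)\}$ gives
$$g_I(x)\le\int_{q\le q(x)}q\le\sqrt{q(x)}\int\sqrt q.$$
Log-concavity gives $\int\sqrt q\le2^k/\sqrt{\sup q}$. By (L2), $\int g_I\le C^k$. Since $g_I(x)^w\le e\,g_I(wx)$, we obtain $\int g_I^w\le(C/w)^k$.

Every convex set $D$ satisfies $|D+[0,\ell]^r|=\sum_I\ell^{r-|I|}|\operatorname{proj}_ID|$. Apply this to the level sets of $g^w$, and use $g(x)\le g_I(\operatorname{proj}_Ix)$:
$$\int\sup_{x+[0,\ell]^r}g^w\,dx\le(\ell+C/w)^r.$$
Averaging over the shift of the grid now gives
$$\mathbb E\sum_Q\sup_{Q/2}g^w\le\lambda^{-r}\int\sup_{(x+[-2,\lambda+1]^r)/2}g^w\,dx\le\Big(1+\frac C{w\lambda}\Big)^r.$$
Together with (6), this proves the lemma. ∎

## 7. The algorithm

**Theorem 11.** *Let $\mathcal K\subset\mathbb R^d$ be a convex body given by a separation oracle and contained in the ball of radius $R\ge4$ about $0$. Suppose it contains a ball of radius $1/R$ centered at a point of $\mathbb Z^n\times\mathbb R^{d-n}$. Then an integer point in the projection of $\mathcal K$ to $\mathbb R^n$ can be found in time $2^{O(n)}\mathrm{poly}(d,\log R)$.*

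Set
$$J=\lceil\log_2\log_2R\rceil,\qquad w_j=2^{-j},\qquad D_j=2^{j+2}C_1.$$
Fix $t_1\ge16C_1$ as in Lemma 10.

### 7.1 Nodes and branching

A node consists of a convex set $K$ in an integer translate of a rational subspace $W_0$, and a flag of rational subspaces
$$W_0\supseteq W_1\supseteq\dots\supseteq W_J=0.$$
We translate by an integer vector so that $K\subset W_0$. Write
$$P_j=K/W_j,\qquad\Lambda_j=(\mathbb Z^n\cap W_0)/W_j,\qquad F_j=W_{j-1}/W_j.$$
At the root, $K$ is the projection of $\mathcal K$, and $W_0=\dots=W_{J-1}=\mathbb R^n$.

At each node, give each $W_0/W_j$ an inner product in which $P_j$ is round. Then perform the first applicable step.

1. **Slice.** Suppose that for some $j\ge1$, the subspace $U=\mathrm{Split}(w_j\Lambda_j,t_1)$ has codimension $r\ge1$. Let $\widehat U\subset W_0$ be its preimage. Create one child for each lattice translate of $\widehat U$ that meets $K$. In it, replace $K$ by that section and each $W_i$ by $W_i\cap\widehat U$.

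2. **Promote.** Suppose that for some $j\ge2$, the subspace $U=\mathrm{Split}(\Lambda_j\cap F_j,D_j)$ has codimension $r\ge1$ in $F_j$. Take a random $4^j$-grid in $N=F_j\cap U^\perp$. Create one child for each cube that meets the projection of $P_j$ onto $N$. In it, restrict $K$ to the preimage of the cube, and replace $W_{j-1}$ by the preimage of $U$.

3. **Finish.** Otherwise, find an integer point of $K$ as follows.

In the last case, $\Lambda_j\cap F_j$ is $D_j$-fine for every $j$. For $j=1$ this holds because no slice step applies and $t_1\ge2D_1$. By Theorem 7 and (1),
$$\mu(K,\mathbb Z^n\cap W_0)\le\sum_{j\ge1}C_1/D_j\le1/4.$$
Shrink $K$ by a factor $3$ about an approximate barycenter. The resulting body $K'$ contains a lattice point. Dadush's algorithm [Da14] finds, in time $2^{O(n)}\mathrm{poly}$, a lattice point in the $3/2$-dilate of $K'$ about its barycenter. This dilate lies in $K$. If $W_0=0$, then $K$ is itself the required point.

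Both branching steps preserve all integer points. Both decrease $\sum_j\dim W_j$, so the depth is at most $nJ$.

### 7.2 The size of the tree

For a sufficiently large constant $b$, define
$$\Phi=\sum_{j=1}^Jw_j\log\mathcal V(P_j,w_j\Lambda_j)+b\sum_{j=0}^{J-1}(j+1)2^{-j}\dim W_j.$$
Always $\Phi\ge0$. At the root, $P_j$ is a point for $j<J$, and $\mathcal V(P_J,w_J\mathbb Z^n)\le(2R/w_J)^n$. Hence $\Phi(\mathrm{root})=O(n)$.

We claim that every branching step satisfies
$$\mathbb E\sum_{\text{children}}e^{\Phi(\text{child})}\le e^{\Phi(\text{parent})}.\tag{7}$$

*Slice step.* By (V1), none of the terms $\mathcal V(P_i,w_i\Lambda_i)$ increases. For level $j$, apply Lemma 10 with $z$ the projection onto $U^\perp$, $w=w_j$ and $\lambda=1/w_j$.

The lattice $\Lambda_j/U$ is $C_2t_1w_j$-sparse. By Lemma 9(a), the circumscribed ball of each cube contains at most $C^r$ of its points. So the sum of $\mathcal V(P_j,w_j\Lambda_j)^{w_j}$ over the children is at most $C^r$ times its value at the parent.

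Meanwhile $\dim W_0$ drops by $r$, and no other dimension increases. The second sum in $\Phi$ therefore drops by at least $br$. This proves (7).

*Promote step.* By (V1), only the term at level $j-1$ can increase. Since no slice step applies, $w_j\Lambda_j$ is $t_1$-fine. Apply Lemma 10 with $s=0$, $w=w_j$ and $\lambda=w_j^{-2}$. The expected sum of $\mathcal V(P_j,w_j\Lambda_j)^{w_j}$ over the children is at most $e^{Cw_jr}$ times its value at the parent.

The new $P_{j-1}$ projects into the old one. Its fibers are parallel to $N$ and lie in cubes of side $4^j+2$. The fiber lattice is $w_{j-1}(\Lambda_j\cap F_j)/U$, which is $C4^j$-sparse. Every section of a unit $r$-cube has volume at most $C^r$, since it lies in a ball of radius $\sqrt r$.

By (V2), $\mathcal V(P_{j-1},w_{j-1}\Lambda_{j-1})$ grows by a factor at most $(C16^j)^r$. This adds at most $Cj2^{-j}r$ to $\Phi$. On the other hand, $\dim W_{j-1}$ drops by $r$, which subtracts $bj2^{1-j}r$. This proves (7) for large $b$.

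By (7), the expected sum of $e^\Phi$ over the nodes at any one depth is at most $e^{\Phi(\mathrm{root})}$. Since $\Phi\ge0$, the expected number of nodes is at most $(nJ+1)2^{O(n)}$.

### 7.3 Implementation

*Oracles and inner balls.* Each $K$ is the projection of the intersection of $\mathcal K$ with a rational polyhedron. Follow the center of the promised ball down the tree. A slice step preserves the radius of the ball within the new affine space. In a promote step, some cube contains the center's image at depth at least $1$. A round body has diameter $O(n)$, so that child retains a ball whose radius is smaller by a factor at most $Cn$.

Along this path the radius therefore stays above $\eta=R^{-1}(Cn)^{-nJ-1}$. The ellipsoid method either certifies that a set contains no ball of radius $\eta$, or finds a ball of radius $\eta/\mathrm{poly}(d)$ in it. We discard sets of the first kind.

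For the remaining sets, [GLS] supplies weak membership oracles for all projections. Their barycenters and covariances can be estimated in polynomial time [KLS]. We use rational inner products and rational, nearly orthonormal grid axes. This changes only absolute constants.

*Listing children.* List the cubes one coordinate at a time, discarding partial cubes by the same test. Each coordinate has $O(n)$ candidate intervals, and each retained partial cube extends to a cube meeting the body. By Lemma 10, the expected number of such cubes is at most $C^ne^\Phi$.

In a slice step, use the grid from Section 7.2. Then list the lattice points in the circumscribed ball of each retained cube, in time $2^{O(n)}\mathrm{poly}$ [DPV].

*Bit sizes.* Let $h=\max_j\log\det(\mathbb Z^n\cap W_j)$. The lattice returned by Split is fine in a norm within a factor $\mathrm{poly}(dR/\eta)$ of the Euclidean quotient norm. So its preimage has log-determinant at most $h+\mathrm{poly}(d,\log R)$.

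A promote step thus adds a fixed polynomial to $h$. By submodularity, a slice step at most doubles $h$ and adds such a polynomial. There are at most $n$ slice steps on a path. Hence reduced bases of the flag have size $2^n\mathrm{poly}(d,\log R)$. Each new inner product and constraint can be chosen with size polynomial in this quantity and $\log(R/\eta)$.

*Errors.* If the subroutines succeed, the expected total work is $2^{O(n)}\mathrm{poly}(d,\log R)$, and the promised path ends in a finish step. Stop after a large constant multiple of this bound. Run each subroutine with error probability much smaller than the reciprocal of the maximum number of calls. Markov's inequality and a union bound complete the proof of Theorem 11. ∎

## 8. Quadratic programming

**Proof of Theorem 1.** A feasible instance has a feasible point of polynomial size. If it is bounded below, it has an optimal point of polynomial size [DDM]. A feasible convex instance is unbounded exactly when there is a direction $u$ with $Au\le0$, $Hu=0$ and $h^Tu<0$, which linear programming detects. So we may add a bounding box of polynomial encoding size.

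For a threshold $t$ and a sufficiently small $\delta=2^{-\mathrm{poly}(\mathrm{size})}$, put
$$\mathcal K_t=\{x:Ax\le b+\delta\mathbf 1,\ f(x)\le t+\delta\}.$$
If some feasible point has value at most $t$, then $\mathcal K_t$ satisfies the hypothesis of Theorem 11 with $\log R$ polynomial.

Conversely, fix an integer point in the projection of $\mathcal K_t$. The least possible maximum violation of the remaining linear system is a rational number of polynomial size, independent of $\delta$. It is at most $\delta$, so it is zero. By Hoffman's error bound, the integer point extends to a feasible point of value at most $t+2^{\mathrm{poly}}\delta$, where this polynomial is also independent of $\delta$.

For each integer part in the box, the remaining convex quadratic program can be solved exactly in polynomial time [KTK]. Its optimal value is rational of polynomial size. Distinct such values therefore differ by at least $2^{-\mathrm{poly}}$. Binary search on $t$, checking each returned integer part in this way, finds an optimal solution. ∎

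**Proof of Theorem 2.** As in [DP23], add a box containing an optimal point $x^*$. Let $\Delta=f_{\max}-f_{\min}$ on the boxed feasible set. Try all $2^n$ parity classes of the integer variables. Let $S$ be the set of feasible points in the class of $x^*$.

For $x,x'\in S$ the midpoint is feasible. So the midpoint argument of [DP23] gives
$$|(x-x')^TH(x-x')|=2\big|f(x)+f(x')-2f(\tfrac{x+x'}2)\big|\le4\Delta.\tag{8}$$

Use Theorem 1 for linear optimization over $S$. Find an affine basis $x^0,\dots,x^m\in S$ of its affine hull, and write $x=x^0+\sum y_i(x^i-x^0)$. Whenever some point of $S$ has $|y_i|>2$, exchange it for $x^i$. This doubles the volume of the simplex. The points can be chosen of uniformly polynomial size, so polynomially many exchanges give $|y_i|\le2$ throughout $S$.

By (8) and polarization, the matrix $\widehat H$ of the quadratic part in these coordinates has entries at most $6\Delta$ in absolute value. Put $\gamma=d\max|\widehat H_{ij}|$. Then $\|\widehat H\|\le\gamma\le6d\Delta$.

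Let $\delta=\epsilon/(64d^2)$. The matrix $\widehat H$ has at most $k$ negative eigenvalues. Approximate orthogonal diagonalization [DP26] gives a rational matrix $B$ with at most $k$ rows such that
$$\|B\|\le2,\qquad\widehat H+\gamma B^TB+\delta\gamma I\succeq0.$$

For each point $u$ of a grid with spacing $\epsilon/(4d)$ covering the ball of radius $4\sqrt d$, use Theorem 1 to minimize over $S$ the convex quadratic function of $y$
$$f+\gamma|By-u|^2+\delta\gamma|y|^2.$$
Each of these functions is at least $f$. Let $y^*$ be the coordinates of $x^*$. For the grid point nearest to $By^*$, the value at $x^*$ is at most
$$f(x^*)+\gamma\Big(\frac{k\epsilon^2}{16d^2}+4d\delta\Big)\le f(x^*)+\epsilon\Delta.$$
So the best point found is $\epsilon$-approximate. There are $(2d/\epsilon)^{O(k)}$ grid points, which gives the stated running time. ∎
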